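\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}
\title{A connection formula for Jackson integrals of Selberg type
and mirror symmetry of the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $n$-dimensional Jackson integral obtained from Aomoto's $q$-Selberg integral by inserting a second pair interaction with parameter $\kappa$. It has one {\it truncation} for each partition of $n$, and these truncations are the vertex functions of the Hilbert scheme of $n$ points in the plane. We prove that their $q$-difference system is unchanged when $\kappa$ is exchanged with the exponent parameter, and we obtain the {\it connection formula} between the solutions fixed by the two asymptotic regimes. This establishes, for $\Hilb^n(\C^2)$ and all $n$, the three-dimensional mirror symmetry of vertex functions conjectured by Aganagic and Okounkov. The mirror symmetry of the elliptic stable envelope follows as a corollary.
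\end{abstract}

{\scriptsize 2020 {\it Mathematics Subject Classification.} Primary 33D67; Secondary 14C05, 39A13}

{\scriptsize {\it Keywords.} Jackson integral; connection formula; vertex function; Hilbert scheme; mirror symmetry}

\section{Introduction}
Selberg's formula
\[
\frac1{n!}\int_{[0,1]^n}\prod_{i=1}^n u_i^{\alpha-1}(1-u_i)^{\beta-1}\prod_{j<k}|u_j-u_k|^{2\tau}du
=\prod_{j=0}^{n-1}\frac{\Gamma(\alpha+j\tau)\Gamma(\beta+j\tau)\Gamma((j+1)\tau)}{\Gamma(\alpha+\beta+(n+j-1)\tau)\Gamma(\tau)}
\]
has $q$-analogues in which the integral becomes a sum over a lattice, called a Jackson integral. Aomoto \cite{Ao} explained these product formulae through a more basic structure, which Ito and Forrester \cite{IF} developed further. The sum solves a $q$-difference equation in $\alpha$. Truncating the lattice to a cone selects a solution with prescribed asymptotic behavior, and solutions selected in different ways are related by a connection formula with $q$-periodic coefficients. An equation of order one leads to a product. For higher order, the problem is to identify the solutions in each asymptotic regime and to connect them; see for instance \cite{IN}.

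We solve this problem for the integrand
\begin{equation}\label{eq:Phi}
\Phi(u)=\prod_{a=1}^n u_a^{\alpha}\frac{(qu_a)_\infty}{(tu_a)_\infty}
\prod_{a,b=1}^n\frac{(tu_a/u_b)_\infty\,(q\kappa u_a/u_b)_\infty}{(qu_a/u_b)_\infty\,(t\kappa u_a/u_b)_\infty}.
\end{equation}
For $\kappa=0$ this is an integrand of Aomoto's A-type \cite[Section 3]{IF}, with $t$ replaced by $q/t$, up to a shift of $\alpha$ and a $q$-periodic factor. For $\kappa\ne0$ there is a truncation $V_\lambda$ for each partition $\lambda$ of $n$. These power series in $z=q^\alpha$ are Okounkov's vertex functions \cite{Ok} of the Hilbert scheme $\Hilb^n(\C^2)$. They solve a $q$-difference system in $z$ and $\kappa$. In general they have poles accumulating at $\kappa=0$, so the solutions regular at $\kappa=0$ form a different basis.

Aganagic and Okounkov \cite{AO} proved that the connection matrix between two such bases is an elliptic stable envelope. They conjectured that the second basis consists of the vertex functions of the mirror variety. The Hilbert scheme is its own mirror, so here the conjecture predicts that {\it the solutions regular at $\kappa=0$ are the same Jackson integrals with the roles of $z$ and $\kappa$ exchanged}.

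Mirror symmetry of vertex functions is known for hypertoric varieties \cite{SZ}, for the cotangent bundle of the full flag variety \cite{Di}, and for bow varieties of finite type A \cite{BD}. The corresponding statement for elliptic stable envelopes in finite type A is proved in \cite{BR}. The Hilbert scheme belongs to affine type A. For it, the leading term at $\kappa=0$ was matched by Dinkins and Smirnov \cite{DS1,DS2}, and consequences of the conjectural symmetry were studied in \cite{KS}. To our knowledge the conjecture itself has been open for general $n$.

Our main result, Theorem \ref{thm:main}, proves it. It has a companion, Theorem \ref{thm:series}, which is an identity of double power series for every partition. Corollary \ref{cor:stab} gives the mirror symmetry of the elliptic stable envelope.

The proof has two steps. We first treat the partition with one row. Its Jackson integral is the trace of a matrix built from the branching rule for the Macdonald functions of Noumi and Shiraishi \cite{NS}, and their duality theorem intertwines this matrix with its mirror image. Closing the branching rule into a cycle is suggested by the periodic series of \cite{Sh,LNS}. Deducing mirror symmetry from local intertwining relations is an idea from physics \cite{HPS}. In the second step we show that this one solution determines the whole $q$-difference system. A proper subsystem would have a Casorati determinant with poles in forbidden positions, and we detect these poles by counting hooks.

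Section \ref{section:def} defines the sums and states the results. Section \ref{section:row} treats one row and Section \ref{section:all} treats all partitions. Three computations with the explicit sums are collected in the Appendix.

\section{The Jackson integral and its truncations}\label{section:def}
We fix real numbers $0<q<1$ and $t>0$ that are algebraically independent over $\Q$. We write $\N=\{0,1,\ldots\}$, $(w)_\infty=\prod_{i\ge0}(1-q^iw)$, $(w)_d=(w)_\infty/(q^dw)_\infty$ and $\theta(w)=(w)_\infty(q/w)_\infty$. Put
\[
G(w)=\frac{(tw)_\infty}{(qw)_\infty},\qquad [w]_d=\frac{(tw)_d}{(qw)_d}=\frac{G(w)}{G(q^dw)}\quad(d\in\Z).
\]
Then
\begin{equation}\label{eq:flip}
[w]_{-d}=(q/t)^d\,[1/(tw)]_d .
\end{equation}

Let $\cP_n$ be the set of partitions of $n$. A box $s=(i,j)$ of $\lambda$ has leg length $l(s)=\lambda'_j-i$ and hook length $h(s)=\lambda_i-j+l(s)+1$. Put $b(\lambda)=\sum_i(i-1)\lambda_i$ and
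\[
\xi_s=\kappa^{\,i-j}t^{\,i-1}.
\]
A reverse plane partition on $\lambda$ is an array $d=(d_s)\in\N^\lambda$ that increases weakly along rows and columns. Its size is $|d|=\sum_s d_s$. The {\it truncated Jackson integral} attached to $\lambda$ is the sum of $\Phi(\xi q^d)/\Phi(\xi)$ over these arrays, that is,
\begin{equation}\label{eq:V}
V_\lambda(z;\kappa,t)=\sum_d z^{|d|}\prod_{s\in\lambda}[\xi_s]_{d_s}
\prod_{s,s'\in\lambda}\frac{[\kappa\xi_s/\xi_{s'}]_{d_s-d_{s'}}}{[\xi_s/\xi_{s'}]_{d_s-d_{s'}}}.
\end{equation}
A bracket in (\ref{eq:V}) that does not involve $\kappa$ has the form $[t^m]_\delta$ or $[t^{-m-1}]_{-\delta}$ with $m,\delta\ge0$, because $d$ is increasing. So it is finite and nonzero. Each term is therefore rational in $\kappa$, and it is regular at $\kappa=0$.

Up to a rescaling of $z$, the series (\ref{eq:V}) is the vertex function of $\Hilb^n(\C^2)$ at the fixed point $\lambda$. The torus weights are $\kappa^{-1}$ and $t\kappa$; see \cite{Ok,Sm1,DS1}. By Lemma \ref{lem:mero}, $V_\lambda$ is meromorphic on $\C\times\C^*$.

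We use the variable $p$ defined by $z=qp/t$. The {\it mirror involution} is
\[
f^\vee(p,\kappa;t)=f(\kappa,p;q/t).
\]
It exchanges $z$ and $t\kappa$. Define
\begin{align}
C_\lambda(\kappa;t)&=\prod_{s\in\lambda}\frac{(q\,t^{l(s)}\kappa^{h(s)})_\infty}{(t^{l(s)+1}\kappa^{h(s)})_\infty},\nonumber\\
F_\lambda(p,\kappa;t)&=C_\lambda(\kappa;t)\,V_\lambda(qp/t;\kappa,t),\nonumber\\
E_\lambda&=\exp\frac{b(\lambda)\log z\,\log (t\kappa)-b(\lambda')\log p\,\log\kappa}{\log q},\nonumber\\
Y_\lambda&=E_\lambda F_\lambda .\nonumber
\end{align}
Note that $E_\lambda^\vee=E_\lambda$. We regard $Y_\lambda$ as a meromorphic function of $(\log p,\log\kappa)$. Let $T_p$ and $T_\kappa$ be the shifts $p\to qp$ and $\kappa\to q\kappa$. A function is {\it periodic} if it is invariant under both. We have
\[
T_\kappa E_\lambda=\chi_\lambda E_\lambda,\qquad \chi_\lambda=z^{b(\lambda)}p^{-b(\lambda')}.
\]
Write $\mu\sim\lambda$ if $b(\mu)=b(\lambda)$ and $b(\mu')=b(\lambda')$. Write $\mu\prec\lambda$ if $|\chi_\mu|<|\chi_\lambda|$ for all small $p$. Exactly one of $\mu\prec\lambda$, $\mu\sim\lambda$, $\lambda\prec\mu$ holds.

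\begin{thm}[connection formula]\label{thm:main}
The families $(Y_\lambda)_{\lambda\in\cP_n}$ and $(Y^\vee_\lambda)_{\lambda\in\cP_n}$ are two bases of solutions of one $q$-difference system in $(p,\kappa)$ with rational coefficients and rank $|\cP_n|$. There are unique periodic meromorphic functions $P_{\lambda\mu}$ such that
\begin{equation}\label{eq:main}
Y_\lambda^\vee=Y_\lambda+\sum_{\mu\prec\lambda}P_{\lambda\mu}\,Y_\mu\qquad(\lambda\in\cP_n).
\end{equation}
The unitriangular matrix $P$ so defined satisfies $P^\vee=P^{-1}$.
\end{thm}

\begin{thm}\label{thm:series}
For every partition $\lambda$, the identity
\begin{equation}\label{eq:series}
C_\lambda(\kappa;t)\,V_\lambda(qp/t;\kappa,t)=C_\lambda(p;q/t)\,V_\lambda(t\kappa;p,q/t)
\end{equation}
holds in the ring of formal power series $\Q(q,t)[[p,\kappa]]$.
\end{thm}

\begin{remark}
The partition $(1^n)$ is the least element for $\prec$. So for $\lambda=(1^n)$, (\ref{eq:series}) is also an identity of meromorphic functions. In general it is only formal. For example, the coefficient of $z^m$ in $V_{(2)}$ has a pole at $t\kappa^2=q^m$. The lower terms in (\ref{eq:main}) remove such poles.
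\end{remark}

\section{The truncation with one row}\label{section:row}
In this section we prove the case $\lambda=(n)$ of Theorem \ref{thm:series}.

\begin{prop}\label{prop:row}
$F_{(n)}=F_{(n)}^\vee$ in $R=\Q(q,t)[[p,\kappa]]$.
\end{prop}

\subsection{Noumi--Shiraishi's setting}
For $x=(x_0,\ldots,x_m)$ and $y=(y_0,\ldots,y_m)$, define $\psi_1=1$ and
\begin{multline}\label{eq:branch}
\psi_{m+1}(x|y;t)=\prod_{i<m}G^\vee(x_m/x_i)\sum_{\nu\in\N^m}c(\nu|y)\prod_{i<m}(x_m/x_i)^{\nu_i}\\
\times\psi_m(x_0,\ldots,x_{m-1}|q^{-\nu_0}y_0,\ldots,q^{-\nu_{m-1}}y_{m-1};t).
\end{multline}
Here $G^\vee(w)=(qw/t)_\infty/(qw)_\infty$ and
\[
c(\nu|y)=\prod_{0\le i<j\le m}\frac{(ty_j/y_i)_{\nu_i}}{(qy_j/y_i)_{\nu_i}}
\prod_{0\le i\le j<m}\frac{(q^{1-\nu_j}y_j/ty_i)_{\nu_i}}{(q^{-\nu_j}y_j/y_i)_{\nu_i}}.
\]
The function $\psi_{m+1}$ is a formal power series in the ratios $x_{i+1}/x_i$ and $y_{i+1}/y_i$, with constant term $1$.

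\begin{prop}[Noumi--Shiraishi \cite{NS}]\label{prop:NS}
We have
\[
\psi_{m+1}(x|y;t)=\psi_{m+1}(y|x;t)=\psi_{m+1}(x|y;q/t).
\]
For $y_i=q^{\mu_i}t^{m-i}$ with $\mu_0\ge\cdots\ge\mu_m$, the series $x^\mu\psi_{m+1}(x|y;t)/\prod_{i<j}G^\vee(x_j/x_i)$ is the Macdonald polynomial $P_\mu(x;q,t)$.
\end{prop}

Put $x^*=(1/x_m,\ldots,1/x_0)$. Macdonald polynomials satisfy $P_\mu(x)=P_{(-\mu_m,\ldots,-\mu_0)}(x^*)$. The coefficients of $\psi_{m+1}$ as a series in $x$ are rational in $y$, so this implies $\psi_{m+1}(x|y;t)=\psi_{m+1}(x^*|y^*;t)$. Together with Proposition \ref{prop:NS} we obtain
\begin{equation}\label{eq:dual}
\psi_{m+1}(x|y;t)=\psi_{m+1}(y^*|x^*;q/t).
\end{equation}

\subsection{A matrix whose trace is the Jackson integral}
For $d=(d_1,\ldots,d_n)\in\N^n$ put $d_0=0$ and $y_a=\kappa^aq^{-d_a}$ for $0\le a\le n$. For $d'\in\N^n$ put $\nu_{a-1}=d'_a-d_{a-1}$ for $1\le a\le n$. We define a matrix over $R$ by
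\[
A(d,d')=p^{\sum_i(n-i)\nu_i}\;c(\nu|y)\prod_{a=1}^nG(y_a)^{-1}
\]
if all $\nu_i\ge0$, and $A(d,d')=0$ otherwise. With $\omega(d)=\sum_a(n+1-a)d_a$, the exponent of $p$ is
\begin{equation}\label{eq:order}
\sum_i(n-i)\nu_i=\omega(d')-\omega(d)+|d| .
\end{equation}

\begin{lem}\label{lem:trace}
$\Tr A=F_{(n)}$.
\end{lem}
\noindent{\bf Proof.}
Put $\bar y_i=q^{-\nu_i}y_i$. Reversing the finite products in the second factor of $c(\nu|y)$ gives
\[
c(\nu|y)=(q/t)^{\sum_i(n-i)\nu_i}\prod_{0\le i<j\le n}\frac{G(y_j/y_i)}{G(y_j/\bar y_i)}\prod_{0\le i\le j<n}\frac{G(\bar y_i/\bar y_j)}{G(y_i/\bar y_j)}.
\]
The entry $A(d,d)$ vanishes unless $d_1\le\cdots\le d_n$. In that case let $u_a=\kappa^{1-a}q^{d_a}$, so that $y_a=\kappa/u_a$ and $\bar y_{a-1}=1/u_a$. By (\ref{eq:order}),
\[
A(d,d)=z^{|d|}\prod_{a=1}^nG(u_a)^{-1}\prod_{a,b=1}^n\frac{G(u_a/u_b)}{G(\kappa u_a/u_b)}.
\]
Hence $A(d,d)/A(0,0)$ is the term of (\ref{eq:V}) for $\lambda=(n)$. Finally, $A(0,0)=\prod_aG(\kappa^a)^{-1}=C_{(n)}(\kappa;t)$. $\square$

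\medskip
Let $B$ be the transpose of $A^\vee$, so that $\Tr B=F_{(n)}^\vee$. For $d,e\in\N^n$ put
\[
S(d,e)=q^{-\sum_ad_ae_{n+1-a}}\,
\psi_n\big((pq^{-e_1},\ldots,p^nq^{-e_n})^*\,\big|\,\kappa q^{-d_1},\ldots,\kappa^nq^{-d_n};t\big)\in R .
\]
By (\ref{eq:dual}), $S^\vee(e,d)=S(d,e)$.

\begin{lem}\label{lem:intertwine}
$AS=SB$.
\end{lem}
\noindent{\bf Proof.}
Take $y$ as above, and define $x$ by $x^*=(1,pq^{-e_1},\ldots,p^nq^{-e_n})$. We apply (\ref{eq:branch}) with $m=n$. There $x_n/x_i=p^{n-i}q^{-e_{n-i}}$. Also $(q^{-\nu_{a-1}}y_{a-1})_a$ is proportional to $(\kappa^aq^{-d'_a})_a$. Therefore
\[
(AS)(d,e)=q^{-\sum_{a=1}^{n-1}d_ae_{n-a}}\,
\frac{\psi_{n+1}(x|y;t)}{\prod_{a=1}^nG^\vee(p^aq^{-e_a})\,G(\kappa^aq^{-d_a})}.
\]
By (\ref{eq:dual}), the right-hand side is unchanged if we apply $\vee$ and exchange $d$ with $e$. Hence $(AS)(d,e)=(A^\vee S^\vee)(e,d)=(SB)(d,e)$. $\square$

\subsection{Comparison of the traces}
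The infinite matrix $S$ need not be invertible over $R$, so Lemma \ref{lem:intertwine} does not give equality of traces at once. Let $v$ be the valuation on $R$ given by the order of vanishing at $p=\kappa=0$.

\begin{lem}\label{lem:powers}
$\Tr A^j=\Tr B^j$ for $j\ge n$.
\end{lem}
\noindent{\bf Proof.}
Consider a nonzero product of $j\ge n$ consecutive entries of $A$ leading from $d$ to $d'$. At each step the coordinates are shifted by one place and the $\nu_i$ are added. After $n$ steps nothing remains of $d$, so $|d'|$ is at most the sum of all the $\nu_i$ used. Hence $v(A^j(d,d'))\ge|d'|$. Likewise $v(B^j(e',e))\ge|e'|$.

Fix $M$, and let the subscript $M$ denote restriction to indices in $\{0,\ldots,M-1\}^n$. From $A^jS=SB^j$ we get $(A^j)_MS_M\equiv S_M(B^j)_M$ modulo terms of order at least $M$. The constant term of $S_M$ is, up to a permutation of columns, a tensor product of the Vandermonde matrices $(q^{-kk'})_{0\le k,k'<M}$. So $S_M$ is invertible over $R$. It follows that $v(\Tr A^j-\Tr B^j)\ge M$, and $M$ is arbitrary. $\square$

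\medskip
\noindent{\bf Proof of Proposition \ref{prop:row}.}
We use Fredholm determinants over a non-archimedean ring, as in \cite{Se}. By (\ref{eq:order}), the principal minor of $A$ on a finite set $J\subset\N^n$ has order at least $\sum_{d\in J}|d|$. Hence $D_A(w)=\det(1-wA)=\sum_ra_rw^r$ is well defined, and $v(a_r)/r\to\infty$. Passing to the limit from finite matrices gives
\[
-wD_A'/D_A=\sum_{j\ge1}w^j\Tr A^j .
\]
The same statements hold for $B$. By Lemma \ref{lem:powers},
\[
w(D_AD_B'-D_A'D_B)=H(w)\,D_AD_B,\qquad H(w)=\sum_{j=1}^{n-1}(\Tr A^j-\Tr B^j)\,w^j .
\]
For $\rho>0$ put $v_\rho(\sum_rf_rw^r)=\min_r(v(f_r)-\rho r)$. By Gauss's lemma, $v_\rho$ is a valuation on series with $v(f_r)/r\to\infty$. It also satisfies $v_\rho(wf')\ge v_\rho(f)$. Thus $v_\rho(H)\ge0$ for every $\rho$. Since $H$ has no constant term, this forces $H=0$. So $\Tr A=\Tr B$, and Lemma \ref{lem:trace} completes the proof. $\square$

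\section{Extension to all partitions}\label{section:all}
\subsection{The $q$-difference system}
Let $K=\C(p,\kappa)$, and let $\cD=K[T_p^{\pm1},T_\kappa^{\pm1}]$ be the ring of $q$-difference operators. Let $\widetilde V_\lambda$ be $V_\lambda$ multiplied by $\Phi(\xi)$, with the infinite products that do not involve $\kappa$ omitted. This is the usual normalization of the vertex function \cite[Section 6]{AO}.

The proof of Theorems \ref{thm:main} and \ref{thm:series} uses one result from geometry. It says that the vertex functions satisfy a rational $q$-difference system, in the K\"ahler and equivariant variables, whose rank is that of the K-theory of the variety. We need only the upper bound.

\begin{prop}[{\cite[Section 8]{Ok}, \cite{OS,Sm1}; see \cite[Section 6]{AO}}]\label{prop:rank}
The vectors $T_p^iT_\kappa^j(\widetilde V_\lambda)_{\lambda\in\cP_n}$, with $i,j\in\Z$, span a space of dimension at most $|\cP_n|$ over $K$.
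\end{prop}

By Lemma \ref{lem:norm}, $Y_\lambda$ and $\widetilde V_\lambda$ differ by a periodic function and by a power of $\kappa$ that does not depend on $\lambda$. So the same bound holds for the vector $Y=(Y_\lambda)_{\lambda\in\cP_n}$.

\subsection{Hooks and orders along $q$-orbits}
For a nonzero rational function $f$ and an orbit $O=x_0q^\Z\subset\C^*$, let $\ord_Of$ be the sum of the orders of $f$ at the points of $O$. This is zero for monomials, and for quotients $u(qx)/u(x)$ with $u$ rational. Put
\[
r_\lambda(x;t)=\frac{C_\lambda(qx;t)}{C_\lambda(x;t)}=\prod_{s\in\lambda}\frac{(t^{l(s)+1}x^{h(s)})_{h(s)}}{(q\,t^{l(s)}x^{h(s)})_{h(s)}} .
\]
Let $N_\lambda(h,l)$ be the number of boxes of $\lambda$ with hook length $h$ and leg length $l$.

For $h\ge1$ and $j\in\Z$, let $O_{h,j}(t)$ be the orbit of $x_0=(qt^{-j})^{1/h}$. The polynomial $(cx^k)_k$ has exactly one zero on this orbit if $cx_0^k\in q^\Z$, and none otherwise. For $k\ge1$ we have $t^ix_0^k\in q^\Z$ if and only if $(k,i)$ is an integer multiple of $(h,j)$. Therefore
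\begin{equation}\label{eq:ord}
\ord_{O_{h,j}(t)}r_\lambda(\cdot\,;t)=\sum_{m\ge1}\big(N_\lambda(mh,mj-1)-N_\lambda(mh,mj)\big).
\end{equation}

\begin{lem}\label{lem:separate}
If $\lambda\ne\mu$, then $r_\lambda/r_\mu$ is not of the form $c\,u(qx)/u(x)$ with $c$ constant and $u$ rational. The functions $C_\lambda(x;t)$, $\lambda\in\cP_n$, are linearly independent over meromorphic functions of $\log x$ that are invariant under $x\to qx$.
\end{lem}
\noindent{\bf Proof.}
By descending induction on $h$, the numbers (\ref{eq:ord}) determine all the differences $N_\lambda(h,j-1)-N_\lambda(h,j)$. Hence they determine $N_\lambda$. They then determine $\lambda$, because $\sum_hN_\lambda(h,l)=\lambda_{l+1}$. This proves the first claim.

It follows that the $C_\lambda$ generate pairwise non-isomorphic difference modules of rank one over $\C(x)$. So they are linearly independent over $\C$. The constants are the only $q$-invariant elements of $\C((x))$, so the Casorati determinant of the $C_\lambda$ is nonzero. This gives the second claim. $\square$

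\medskip
We shall also use the equidistribution of hooks.

\begin{prop}[Bessenrodt \cite{Be}, Bacher--Manivel \cite{BM}]\label{prop:BBM}
For fixed $n$ and $h$, the sum $\sum_{\lambda\in\cP_n}N_\lambda(h,l)$ is the same for all $l\in\{0,\ldots,h-1\}$.
\end{prop}

\subsection{One row determines the system}
Let $I\subset\cD$ be the left ideal of operators that annihilate $Y_{(n)}$. After clearing denominators, an operator kills $Y_{(n)}$ if and only if it kills the formal expansion $E_{(n)}F_{(n)}$ with $F_{(n)}\in R$. The same is true for $Y^\vee_{(n)}$. So by Proposition \ref{prop:row},
\begin{equation}\label{eq:selfdual}
I\ \text{is also the annihilator of}\ Y_{(n)}^\vee .
\end{equation}

\begin{lem}\label{lem:subset}
There is a subset $\Lambda\subset\cP_n$ containing $(n)$ such that $\dim_K\cD/I=|\Lambda|$ and $IY_\lambda=0$ for all $\lambda\in\Lambda$. For any basis $(L_i)$ of $\cD/I$, the determinant $\det(L_iY_\lambda)_{\lambda\in\Lambda}$ is nonzero.
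\end{lem}
\noindent{\bf Proof.}
Let $\cK=\C(\kappa)((p))$ and $\Omega_\lambda=\cK\,E_\lambda C_\lambda(\kappa;t)$. This is a difference module of rank one over $\cK$, and it contains $Y_\lambda$. An isomorphism $\Omega_\lambda\cong\Omega_\mu$ would give $u\in\cK$ with $\chi_\lambda r_\lambda=\chi_\mu r_\mu\,T_\kappa u/u$. Taking leading coefficients in $p$ and using Lemma \ref{lem:separate}, we get $\lambda=\mu$. Hence every submodule of $\bigoplus_\lambda\Omega_\lambda$ is a sum of some of the $\Omega_\lambda$.

In particular the map $\cK\otimes_K\cD Y\to\bigoplus_\lambda\Omega_\lambda$ is surjective. By Proposition \ref{prop:rank} it is an isomorphism. The submodule $\cK\otimes_KIY$ corresponds to $\bigoplus_{\lambda\notin\Lambda}\Omega_\lambda$ for some $\Lambda$ containing $(n)$. Since $\cD/I\cong\cD Y/IY$, we obtain $\cK\otimes_K\cD/I\cong\bigoplus_{\lambda\in\Lambda}\Omega_\lambda$. All the claims follow. $\square$

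\medskip
The next lemma is a form of the Ore--Sato theorem.

\begin{lem}\label{lem:OS}
Let $f,g\in K^*$ satisfy $f\,T_pg=g\,T_\kappa f$. Let $f_0(p)$ be the leading coefficient of $f$ at $\kappa=0$, and let $O$ be a $q$-orbit in the variable $p$. Then $\ord_Of(\cdot,\kappa)=\ord_Of_0$ for all $\kappa$ outside a countable set.
\end{lem}
\noindent{\bf Proof.}
Factor $f$ and $g$ into irreducible Laurent polynomials, and group the factors into orbits under $T_p$ and $T_\kappa$.

On a free orbit, the exponents in $f$ and $g$ are recorded by elements $\varphi,\gamma\in\Z[T_p^{\pm1},T_\kappa^{\pm1}]$ with $(T_\kappa-1)\varphi=(T_p-1)\gamma$. So $T_p-1$ divides $\varphi$, and this part of $f$ has the form $T_pu/u$. It contributes zero to both sides.

If the orbit is not free, the exponents of the irreducible polynomial lie on a line. So the polynomial is a binomial $p^i\kappa^j-c$, up to a monomial. For $j=0$ it contributes equally to both sides. For $j\ne0$ it contributes zero to both sides when $\kappa$ is generic. $\square$

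\begin{prop}\label{prop:full}
$\Lambda=\cP_n$. Moreover, $(Y_\lambda)_{\lambda\in\cP_n}$ and $(Y^\vee_\lambda)_{\lambda\in\cP_n}$ are both bases, over the periodic functions, of the space of meromorphic solutions of $I$.
\end{prop}
\noindent{\bf Proof.}
Apply Lemma \ref{lem:subset} with $q/t$ in place of $t$, and use (\ref{eq:selfdual}). This gives a subset $\Lambda'$ containing $(n)$, with $|\Lambda'|=|\Lambda|$, such that the $Y_\lambda^\vee$ with $\lambda\in\Lambda'$ are solutions of $I$. Choose a basis $(L_i)$ of $\cD/I$ consisting of monomials in the shifts. The determinants
\[
D=\det(L_iY_\lambda)_{\lambda\in\Lambda},\qquad D'=\det(L_iY^\vee_\lambda)_{\lambda\in\Lambda'}
\]
are nonzero. They come from the same first order matrix system, so
\[
T_pD/D=T_pD'/D'=f\in K,\qquad T_\kappa D/D=T_\kappa D'/D'=g\in K .
\]
Let $1\le j\le h-1$ and $O=O_{h,j}(q/t)$. We evaluate $\ord_Of$ in two ways.

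First write $D=U\prod_{\lambda\in\Lambda}E_\lambda C_\lambda(\kappa;t)$, and fix a generic $\kappa$. Then $U$ is a nonzero meromorphic function of $p\in\C$, and $U(qp)/U(p)$ is a constant multiple of $f$. Since $j\ne h$, no power of $z=qp/t$ lies in $q^\Z$ when $p\in O$. By Lemma \ref{lem:mero}, $U$ is holomorphic at all points of $O$. It has no zeros at the points of $O$ near $0$. Summing the orders of $U(qp)/U(p)$ along $O$, we find that $-\ord_Of$ equals the order of $U$ at the points of $O$ near infinity. Hence
\[
\ord_Of\le0 .
\]

Next write $D'=U'\prod_{\lambda\in\Lambda'}E_\lambda C_\lambda(p;q/t)$, where $U'\in\C(p)((\kappa))$. Let $u(p)$ be the leading coefficient of $U'$. Then $f_0$ is a constant multiple of
\[
\frac{u(qp)}{u(p)}\prod_{\lambda\in\Lambda'}r_\lambda(p;q/t).
\]
By Lemma \ref{lem:OS} and (\ref{eq:ord}), we conclude that
\[
\sum_{\lambda\in\Lambda'}\sum_{m\ge1}\big(N_\lambda(mh,mj-1)-N_\lambda(mh,mj)\big)\le0 .
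\]
By Proposition \ref{prop:BBM}, the same sum taken over all of $\cP_n$ is zero. So the numbers $N(h,l)=\sum_{\lambda\in\cP_n\setminus\Lambda'}N_\lambda(h,l)$ satisfy
\begin{equation}\label{eq:ineq}
\sum_{m\ge1}\big(N(mh,mj-1)-N(mh,mj)\big)\ge0\qquad(1\le j\le h-1).
\end{equation}

Suppose that $\Lambda'\ne\cP_n$. Let $h$ be the largest hook length that occurs in a partition outside $\Lambda'$. For this $h$, (\ref{eq:ineq}) reads $N(h,0)\ge N(h,1)\ge\cdots\ge N(h,h-1)$. Hence $N(h,0)>0$. So some $\lambda\notin\Lambda'$ has a box with hook length $h$ and leg length $0$. By the maximality of $h$, this box is $(1,1)$. Then $\lambda=(n)$, which is a contradiction.

Thus $\Lambda'=\cP_n$, and so $\Lambda=\cP_n$. The last assertion follows from $D\ne0$ and $D'\ne0$ by Cramer's rule. $\square$

\subsection{Proof of the main theorems}
\noindent{\bf Proof of Theorem \ref{thm:main}.}
By Proposition \ref{prop:full} there is a unique invertible periodic matrix $Q$ such that $Y_\mu=\sum_\nu Q_{\mu\nu}Y_\nu^\vee$. Take a generic $\kappa$ and a generic small $p$. Replace $\kappa$ by $q^k\kappa$ and let $k\to\infty$. Since $F_\nu^\vee$ is holomorphic at $\kappa=0$, we have
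\[
Y_\nu^\vee(p,q^k\kappa)=E_\nu(p,\kappa)\,\chi_\nu^k\,\big(C_\nu(p;q/t)+o(1)\big).
\]
By Lemma \ref{lem:limit}, $Y_\nu(p,q^k\kappa)$ has the same asymptotic behavior.

Fix $\mu$. Let $\Gamma$ be the largest class for $\sim$ that contains some $\nu$ with $Q_{\mu\nu}\ne0$. By Lemma \ref{lem:separate}, $\sum_{\nu\in\Gamma}Q_{\mu\nu}C_\nu(p;q/t)\ne0$. Comparing the dominant terms shows that $\mu\in\Gamma$ and that this sum equals $C_\mu(p;q/t)$. Using Lemma \ref{lem:separate} again, we get $Q_{\mu\nu}=\delta_{\mu\nu}$ for $\nu\in\Gamma$. Hence $Q$, and with it $P=Q^{-1}$, has the unitriangular form stated in (\ref{eq:main}). Applying $\vee$ to $Y^\vee=PY$ gives $Y=P^\vee Y^\vee$. Therefore $P^\vee=P^{-1}$. $\square$

\medskip
\noindent{\bf Proof of Theorem \ref{thm:series}.}
We work over $\C((p))((\kappa))$, with the two exponentials that make up $E_\lambda$ adjoined as invertible symbols. The formal expansions of $Y_\lambda$ and of all the $Y_\nu^\vee$ are solutions of $I$, and $D'$ is invertible. By Cramer's rule,
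\[
Y_\lambda=\sum_\nu c_\nu Y^\vee_\nu,\qquad c_\nu=u_\nu E_\lambda/E_\nu,\qquad u_\nu\in\C((p))((\kappa)),
\]
and each $c_\nu$ is invariant under both shifts.

If $u_\nu\ne0$, the leading term of $T_\kappa c_\nu=c_\nu$ gives $\chi_\lambda/\chi_\nu\in q^\Z$. So $\nu\sim\lambda$. In that case $E_\nu=E_\lambda$, and $u_\nu$ is invariant under both shifts, so it is a constant. Thus $F_\lambda=\sum_{\nu\sim\lambda}c_\nu F_\nu^\vee$ with $c_\nu\in\C$.

Now set $\kappa=0$. By Lemma \ref{lem:limit} we obtain $C_\lambda(p;q/t)=\sum_\nu c_\nu C_\nu(p;q/t)$. Lemma \ref{lem:separate} gives $c_\nu=\delta_{\lambda\nu}$. $\square$

\subsection{The connection matrix and the elliptic stable envelope}
In our notation, the pole subtraction theorem of Aganagic and Okounkov \cite[Section 6]{AO} says the following. Take the matrix of restrictions of the elliptic stable envelope of $\Hilb^n(\C^2)$ to the fixed points, for the chamber $\kappa\to0$. After its rows and columns are multiplied by the theta functions and exponentials given there, it becomes a periodic matrix $\Pi$ with two properties:
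\begin{enumerate}
\item[(i)] $\Pi$ is triangular for the dominance order, with nonzero diagonal;
\item[(ii)] for generic $p$, the function $E_\lambda^{-1}\sum_\mu\Pi_{\lambda\mu}Y_\mu$ is meromorphic at $\kappa=0$.
\end{enumerate}
An explicit formula for this stable envelope is given in \cite{Sm2}.

\begin{cor}\label{cor:stab}
We have $P_{\lambda\mu}=\Pi_{\lambda\mu}/\Pi_{\lambda\lambda}$. Thus the elliptic stable envelope of $\Hilb^n(\C^2)$, normalized to have diagonal $1$, carries the vertex functions to their mirror images. The mirror involution takes this matrix to its inverse.
\end{cor}
\noindent{\bf Proof.}
Write $\sum_\mu\Pi_{\lambda\mu}Y_\mu=\sum_\nu c_\nu Y_\nu^\vee$ with periodic $c_\nu$. By (ii) and Cramer's rule, $c_\nu E_\nu/E_\lambda$ is meromorphic at $\kappa=0$. As in the preceding proof, this forces $c_\nu=0$ unless $\nu\sim\lambda$. For $\nu\sim\lambda$, (\ref{eq:main}) gives $c_\nu=\Pi_{\lambda\nu}$. The function $b$ is strictly monotone for the dominance order, so distinct partitions with $\nu\sim\lambda$ are incomparable. By (i), $c_\nu=0$ for $\nu\ne\lambda$. Hence $\sum_\mu\Pi_{\lambda\mu}Y_\mu=\Pi_{\lambda\lambda}Y_\lambda^\vee$. $\square$

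\appendix
\section{Appendix -- Properties of the truncated sums}
For a monomial $w$ in $\kappa$ and $t$, we write $\deg w$ for its degree in $\kappa$.

\begin{lem}\label{lem:mero}
The series $V_\lambda$ converges for $|z|<1$ and extends to a meromorphic function on $\C\times\C^*$. Its poles lie on the sets $z^m\in q^\Z$ with $1\le m\le n$, and on finitely many sets $\kappa^mt^j\in q^\Z$ with $m\ne0$.
\end{lem}
\noindent{\bf Proof.}
Group the arrays $d$ according to their ordered level sets. In one group, the positive values of $d$ are $g_1,\ g_1+g_2,\ \ldots,\ g_1+\cdots+g_r$, where the $g_i\ge1$ are arbitrary. We have $|d|=\sum_im_ig_i$ with fixed $1\le m_i\le n$.

Apply (\ref{eq:flip}) to every bracket with a negative index. For each pair $(s,s')$ the resulting powers of $q/t$ cancel between numerator and denominator. The term of (\ref{eq:V}) then becomes $\prod_iz^{m_ig_i}$, times a factor independent of $g$, times a fixed finite product of functions $G(wX)^{\pm1}$. Here $w$ is a monomial in $\kappa$ and $t$, and $X$ is a nonempty product of some of the $X_i=q^{g_i}$. If $\deg w=0$, then $w=t^m$ with $m\ge0$, and the factor is finite and nonzero. The other factors are singular only when $w$ or $tw$ lies in $q^\Z$.

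Let $\kappa$ range over a compact subset of $\C^*$. Choose $M$ so that all the $G(wX)^{\pm1}$ are holomorphic for $|X|\le q^{M-1}$. Treat the finitely many values $g_i<M$ separately. In the remaining variables $X_i$, expand the product in a Taylor series on the polydisc $|X_i|\le q^{M-1}$. Summation over $g_i\ge M$ replaces $X_i^k$ by
\[
\frac{(z^{m_i}q^k)^M}{1-z^{m_i}q^k}.
\]
The resulting series converges locally uniformly away from the stated poles. $\square$

\begin{lem}\label{lem:norm}
The quotient $\kappa^{\binom n2\log(q/t)/\log q}\,\widetilde V_\lambda/Y_\lambda$ is periodic.
\end{lem}
\noindent{\bf Proof.}
Write
\[
\mathcal T=\sum_s\xi_s+(\kappa-1)\sum_{s,s'}\xi_s/\xi_{s'}=\sum_wm_w\,w ,
\]
where $w$ runs over monomials. By definition,
\[
\widetilde V_\lambda=V_\lambda\,\exp\Big(\frac{\log z\,\big(b(\lambda)\log (t\kappa)-b(\lambda')\log\kappa\big)}{\log q}\Big)\prod_{\deg w\ne0}G(w)^{-m_w}.
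\]
The arm--leg formula for the tangent space of the Hilbert scheme \cite[Proposition 5.8]{Na} reads
\begin{equation}\label{eq:tangent}
\sum_wm_w\big(w+1/(tw)\big)=\sum_s\big(\kappa^{h(s)}t^{l(s)}+\kappa^{-h(s)}t^{-l(s)-1}\big).
\end{equation}
For $\deg w<0$ we use $G(w)^{-1}=G(1/(tw))^{-1}\,\theta(qw)/\theta(tw)$. By (\ref{eq:tangent}), the product of the $G(w)^{-m_w}$ becomes $C_\lambda(\kappa;t)$ times a quotient of theta functions. The shift $T_\kappa$ multiplies this quotient by $(q/t)^{\sigma_-}$, where $\sigma_\pm=\sum_{\pm\deg w>0}m_w|\deg w|$.

From (\ref{eq:tangent}) and the definition of $\mathcal T$, we have
\[
\sigma_++\sigma_-=\sum_sh(s)=n+b(\lambda)+b(\lambda'),\qquad
\sigma_+-\sigma_-=n^2+b(\lambda)-b(\lambda').
\]
So $\sigma_-=b(\lambda')-\binom n2$. The claim follows because $\log z=\log p+\log(q/t)$. $\square$

\medskip
The last lemma is a result of Dinkins and Smirnov \cite{DS1,DS2}. To fix the normalization, we derive it from the following theorem of Okada \cite{Oka}. For a reverse plane partition $d$ on $\lambda$, put $d_{ij}=0$ if $i\le0$ or $j\le0$, and let
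\[
W(d)=\prod_{(i,j)\in\lambda}\prod_{m\ge0}
\frac{[t^m]_{d_{ij}-d_{i-m,j-m-1}}\,[t^m]_{d_{ij}-d_{i-m-1,j-m}}}
{[t^m]_{d_{ij}-d_{i-m,j-m}}\,[t^m]_{d_{ij}-d_{i-m-1,j-m-1}}}.
\]
Then
\begin{equation}\label{eq:Okada}
\sum_dW(d)\prod_{(i,j)\in\lambda}z_{j-i}^{d_{ij}}=\prod_{s\in\lambda}\frac{(tZ_s)_\infty}{(Z_s)_\infty},
\end{equation}
where $Z_s$ is the product of the $z_{j-i}$ over the boxes $(i,j)$ in the hook of $s$.

\begin{lem}\label{lem:limit}
As a power series in $p$, $F_\lambda(p,0;t)=C_\lambda(p;q/t)$. For generic $\kappa$ and small $p$, this is also the limit of $F_\lambda(p,q^k\kappa;t)$ as $k\to\infty$.
\end{lem}
\noindent{\bf Proof.}
As $\kappa\to0$, the bracket $[w]_\delta$ tends to $1$ if $\deg w>0$ and to $(t/q)^\delta$ if $\deg w<0$. So a pair of boxes contributes to the limit of (\ref{eq:V}) only if the boxes lie on the same or adjacent diagonals. After (\ref{eq:flip}) is applied to the brackets $[t^{-m-1}]_{-\delta}$, the brackets of degree zero give exactly $W(d)$. What remains is a power of $q/t$, whose exponent is the sum of the following terms:
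\begin{itemize}
\item $-d_{ij}$, for each box with $j>i$;
\item $d_{ij}-d_{i-m,j-m-1}$, for each such pair of boxes of $\lambda$ with $m\ge0$;
\item $-(d_{ij}-d_{i-m-1,j-m-1})$, for each such pair of boxes of $\lambda$ with $m\ge0$.
\end{itemize}
Note that $\min(i,j-1)-\min(i-1,j-1)$ is $1$ for $j>i$ and $0$ otherwise. So the coefficient of $d_{ij}$ in this exponent is
\[
\#\{m\ge0:(i+m+1,j+m+1)\in\lambda\}-\#\{m\ge0:(i+m,j+m+1)\in\lambda\}=-\varepsilon_{j-i}.
\]
Here $\varepsilon_c=1$ if the last box on the diagonal $j-i=c$ has a right neighbor in $\lambda$, and $\varepsilon_c=0$ otherwise. The limit is therefore (\ref{eq:Okada}) with $z_c=z(t/q)^{\varepsilon_c}$.

The hook of $s$ meets the same diagonals as the corresponding rim hook. Exactly $h(s)-l(s)-1$ of these diagonals have $\varepsilon_c=1$. Hence $Z_s=(q/t)^{l(s)+1}p^{h(s)}$, which gives the first claim.

For generic $\kappa$, the quotients $(1-tw)/(1-qw)$ are bounded above and below in absolute value on each of the finitely many orbits $wq^\Z$ with $\deg w\ne0$ that occur. So the terms of $V_\lambda(z;q^k\kappa,t)$ are bounded by $(c|z|)^{|d|}$, with $c$ independent of $k$. The second claim follows by dominated convergence. $\square$

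\end{document}
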